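\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{On the isotopy problem for hyperbolic positive braid knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that conjugacy of pseudo-Anosov mapping classes of punctured surfaces can be decided in time bounded by one polynomial in the length of the input and the complexity of the surface.
We deduce that isotopy of hyperbolic positive braid knots and conjugacy of pseudo-Anosov braids can be decided in polynomial time, with no restriction on the number of strands.
\end{abstract}
\maketitle

\section{Introduction}

Every positive braid knot has a complete invariant that is easy to write down, but not obviously easy to compare: its monodromy.

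Let~$K$ be a knot that is the closure of a positive braid. By a theorem of Stallings~\cite{St}, it is fibred, and its monodromy~$\varphi$ is an explicit product of Dehn twists on a once-punctured surface. The conjugacy class of~$\varphi$ determines~$K$ by a theorem of Gordon and Luecke~\cite{GL}, and~$K$ is hyperbolic exactly if~$\varphi$ is pseudo-Anosov by a theorem of Thurston~\cite{Th}. Comparing hyperbolic positive braid knots is therefore an instance of the conjugacy problem for pseudo-Anosov mapping classes.

This problem is decidable by work of Hemion~\cite{He}, and its complexity has mostly been studied on a fixed surface. There, conjugators have linear length by a result of Masur and Minsky~\cite{MM}, and Bell placed the problem in~$\mathrm{NP}\cap\text{co-}\mathrm{NP}$~\cite{Be}. Bell and Webb compute the Nielsen--Thurston type in polynomial time~\cite{BW}, and Margalit, Strenner, Taylor and Yurtta\c{s} compute the stretch factor and the invariant laminations in quadratic time~\cite{MSTY}. Both groups have announced polynomial solutions to the conjugacy problem on a fixed surface. However, such bounds say nothing about positive braid knots, since only finitely many of them have a given genus.

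In this article, the surface is part of the input. We give an algorithm for pseudo-Anosov conjugacy that is polynomial in this sense (Theorem~\ref{conjugacy_thm}), and apply it to braids and their closures (Theorem~\ref{braid_thm}).

\subsection{The conjugacy problem}
Let~$S$ be a closed connected oriented surface and let~$P\subset S$ be a finite nonempty set with~$\chi(S\setminus P)<0$. Mapping classes preserve the orientation and may permute~$P$. A \emph{code of size~$(n,\ell)$} consists of an ideal triangulation~$T_0$ of~$S\setminus P$ with~$n$ edges, a sequence of~$\ell$ flips leading through triangulations~$T_0,T_1,\dots,T_\ell$, and an orientation-preserving combinatorial isomorphism~$T_\ell\to T_0$. It defines a mapping class~$\varphi$ with~$\varphi(T_\ell)=T_0$. Every mapping class has a code, since any two ideal triangulations are connected by flips~\cite{Ha}.

\begin{thm}
\label{conjugacy_thm}
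There is an algorithm that takes codes of sizes~$(n,\ell)$ and~$(n',\ell')$ for two mapping classes, at least one of which is pseudo-Anosov, and decides whether they are conjugate in time polynomial in~$n+\ell+n'+\ell'$. If each of the two classes fixes a specified puncture, one may also require the conjugating map to match these punctures.
\end{thm}

The closest result we know of is due to Baroni, who computes the Nielsen--Thurston type in time polynomial in both the input and the surface~\cite{Ba}. To our knowledge, no such bound was known for the conjugacy problem.

The invariant we compute is Agol's periodic splitting sequence~\cite{Ag}, which Bell also uses~\cite{Be}. Three estimates make the computation polynomial. Firstly, the invariant lamination is an eigenvector of one of~$2^\ell$ matrices, and polynomially many iterations single out the right one. The idea of finding the matrix by iteration is from~\cite{MSTY}, and bounds on algebraic numbers are used for this problem in~\cite{Be}. We combine the two with Penner's lower bound on the stretch factor~\cite{Pe}. Secondly, we give a weight below which the splitting sequence is periodic. This is a quantitative form of Agol's theorem. Thirdly, we show that this weight is reached after polynomially many splits.

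\subsection{Braids and their closures}
A braid word is \emph{homogeneous} if every generator~$\sigma_i$ occurs, and always with the same sign. In particular, a positive word whose closure is a knot is homogeneous.

\begin{thm}
\label{braid_thm}
The following problems can be solved in time polynomial in the word lengths and the numbers of strands.
\begin{enumerate}
\item[(i)] Given two homogeneous braid words whose closures are knots, at least one of them hyperbolic, decide whether these oriented knots are isotopic.
\item[(ii)] Given two arbitrary braid words on the same number of strands, at least one of them pseudo-Anosov, decide whether they are conjugate.
\end{enumerate}
\end{thm}

For alternating links, a polynomial equivalence algorithm was given by Haider and Tsvietkova~\cite{HT}. A solution to the conjugacy problem for braids that is polynomial in both the length and the number of strands is the goal of a programme of Birman, Gebhardt and Gonz\'alez-Meneses, who achieved it for periodic braids~\cite{BGG1,BGG3}. Part~(ii) settles the pseudo-Anosov case, by a different method.

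\begin{remark}\emph{
We do not treat closed surfaces, nor pairs of reducible mapping classes. In particular, Theorem~\ref{braid_thm} does not compare two satellite knots, and so it falls short of the isotopy problem for all positive braids. We have not tried to optimise any exponents.
}\end{remark}

\noindent
\textbf{Organisation.}
Section~\ref{background} fixes our conventions on laminations and train tracks. We compute the invariant lamination in Section~\ref{lamination_section}, and locate the periodic part of the splitting sequence in Section~\ref{splitting_section}. Theorems~\ref{conjugacy_thm} and~\ref{braid_thm} are proved in Sections~\ref{length_section} and~\ref{braid_section}, respectively.

\section{Laminations and train tracks}
\label{background}

We give~$S\setminus P$ a complete hyperbolic metric of finite area. Edges of triangulations are geodesics, and measured laminations are geodesic and compactly supported. References for this section are~\cite{FLP,FG,PH}.

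\subsection{Weights}
The \emph{weight}~$x_e$ of an edge~$e$ is its transverse measure with respect to a given measured lamination. The nonnegative vectors~$x=(x_e)$ that satisfy the triangle inequalities in every triangle correspond bijectively to sums of a measured lamination and of peripheral curves with nonnegative weights. A mapping class permutes the weights of the peripheral curves.

Consider a flip of an edge~$e$ to an edge~$e'$. Let~$Q$ be a lift of the surrounding quadrilateral to the universal cover, with sides~$a,b,c,d$ in cyclic order, and put
$$D=x_a+x_c-x_b-x_d.$$
A leaf that meets~$Q$ either cuts off a corner or joins two opposite sides. The leaves from~$a$ to~$c$ have measure~$\max(D,0)/2$, and those from~$b$ to~$d$ have measure~$\max(-D,0)/2$. Furthermore,
\begin{equation}
\label{flip_eq}
x_{e'}=\max(x_a+x_c,\,x_b+x_d)-x_e.
\end{equation}
For the flip from~$T_j$ to~$T_{j+1}$ in a code, we write~$Q_j$ and~$D_j$.

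Now let~$\varphi$ be pseudo-Anosov, with a code of size~$(n,\ell)$. There are a measured lamination~$\Lambda$ and a number~$\lambda>1$ with~$\varphi(\Lambda)=\lambda\Lambda$. Up to scale,~$\Lambda$ is the only nonzero measured lamination that~$\varphi$ multiplies by a factor greater than one. It is minimal and has no closed leaves, and its complementary regions are ideal polygons with at most one puncture. We normalise it so that the weights of the edges of~$T_0$ sum to one.

If~$S$ has genus~$g$, then~$n=6g-6+3|P|$, and Penner's bound~\cite{Pe} states that~$\log\lambda\ge \log 2/(12g-12+4|P|)$. Hence,~$\lambda\ge 2^{1/(2n)}$. We extend the flip sequence to all integer indices by~$T_{j-\ell}=\varphi(T_j)$. Then, for~$N\ge0$,
\begin{equation}
\label{decay_eq}
\text{every edge of }T_{-N\ell}\text{ has weight at most }\lambda^{-N}\le 2^{-N/(2n)}.
\end{equation}

\subsection{Tracks}
A \emph{track} is a trivalent train track in~$S\setminus P$ together with positive weights~$w$ on its branches that satisfy the switch conditions, considered up to isotopy. We write~$c\tau$ for the track~$\tau$ with all weights multiplied by~$c>0$. Replacing the branches by foliated rectangles, we obtain a measured lamination, which we say~$\tau$ \emph{carries}. The transverse segments of the rectangles are the \emph{ties}. Every switch has one large and two small half-branches. A branch is \emph{large} if both its halves are. For example, a branch of maximal weight is large.

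Draw a large branch~$e$ horizontally, with small half-branches~$u_1$ above~$u_2$ at its left end and~$v_1$ above~$v_2$ at its right end. If~$w(u_1)>w(v_1)$, the \emph{split} of~$e$ replaces it by a branch~$e'$ of weight
$$w(e')=w(e)-w(u_2)-w(v_1),$$
so that~$u_1$ forks into~$v_1$ and~$e'$, while~$e'$ and~$u_2$ merge into~$v_2$. The case~$w(u_1)<w(v_1)$ is symmetric. If~$w(u_1)=w(v_1)$, the split is \emph{central}: it deletes~$e$ and joins~$u_1$ to~$v_1$ and~$u_2$ to~$v_2$. A split cuts the rectangles along leaves, so the new ties are contained in the old ones.

Three half-branches~$y_1,y_2,y_3$, in this order, can merge into one in two ways, namely as~$(y_1y_2)y_3$ or as~$y_1(y_2y_3)$. Passing from one way to the other is a \emph{shift} with \emph{middle}~$y_2$. Splits and shifts do not change the carried lamination.

For a triangulation~$T$, let~$\tau_T$ be the following track carrying~$\Lambda$. Take one branch across every edge and one across every corner of a triangle, weighted by the measure of the corresponding leaf segments. Then delete the branches of weight zero and erase bivalent switches. The track~$\tau_T$ has at most~$3n$ branches. Finally, every track that carries the lamination~$\Lambda$ of a pseudo-Anosov class \emph{fills}: it is connected, and each component of its complement in~$S$ is a disc containing at most one point of~$P$.

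\section{Finding the invariant lamination}
\label{lamination_section}

Fix a code of size~$(n,\ell)$. A sign vector~$\kappa\in\{+,-\}^\ell$ selects, for every flip, one of the two terms of the maximum in~\eqref{flip_eq}, where~$+$ stands for~$x_a+x_c$. With this choice, the weights of all the~$T_j$ become integer linear forms in the weight vector~$x$ of~$T_0$. The absolute values of the coefficients of each form sum to at most~$3^\ell$. Let~$C_\kappa$ be the cone defined by~$x\ge0$, the triangle inequalities of~$T_0$, and the linear inequalities~$\kappa_jD_j\ge0$. On~$C_\kappa$, the selected terms are the correct ones, so~$\varphi$ acts by an integer matrix~$A_\kappa$. All its eigenvalues have absolute value at most~$3^\ell$. For a real eigenvalue~$t>1$ of~$A_\kappa$, we set
$$X_{\kappa,t}=\Big\{x\in C_\kappa\ :\ \sum x_e=1,\ A_\kappa x=tx\Big\}.$$
A point of~$X_{\kappa,t}$ has no peripheral part, so it is a measured lamination that~$\varphi$ multiplies by~$t$. If~$\varphi$ is pseudo-Anosov and~$\Lambda\in C_\kappa$, it follows that~$X_{\kappa,\lambda}=\{\Lambda\}$ and that~$X_{\kappa,t}$ is empty for every other~$t$.

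We define
$$H=\big(8(n+1)9^\ell\big)^{n+1},\qquad \eta=H^{-n}.$$
Note that~$\log(1/\eta)$ is bounded by a polynomial in~$n$ and~$\ell$.

\begin{lem}
\label{determinant_lemma}
Let~$t$ be an eigenvalue of~$A_\kappa$. Consider square matrices of size at most~$n+1$ with entries of the form~$u+vt$, for integers~$|u|,|v|\le4\cdot3^\ell$. A nonzero quotient of the determinants of two such matrices has absolute value at least~$\eta$.
\end{lem}

\begin{proof}
Each determinant is an algebraic integer in the field~$\mathbb{Q}(t)$, which has degree at most~$n$. The conjugates of~$t$ are eigenvalues of~$A_\kappa$, so all conjugates of the determinant have absolute value at most~$H$. If the determinant is nonzero, their product is a nonzero integer. Its absolute value thus lies between~$H^{-(n-1)}$ and~$H$.
\end{proof}

\begin{lem}
\label{gap_lemma}
Let~$\varphi$ be pseudo-Anosov. For the lamination~$\Lambda$, the weights of the edges of~$T_0,\dots,T_\ell$ and the numbers~$|D_0|,\dots,|D_{\ell-1}|$ are all either zero or at least~$\eta$.
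\end{lem}

\begin{proof}
Choose~$\kappa$ with~$\Lambda\in C_\kappa$. Since~$\Lambda$ is a vertex of the polytope~$X_{\kappa,\lambda}$, it is the unique solution of~$n$ linear equations taken from the defining constraints. One of them is~$\sum x_e=1$, as the others are homogeneous. Let~$M$ be the matrix of these equations. By Cramer's rule, the value of a linear form~$f$ at~$\Lambda$ is~$\det M_f/\det M$, where~$M_f$ arises from~$M$ by replacing the row of ones with~$f$. Now apply Lemma~\ref{determinant_lemma}.
\end{proof}

The iterates of a curve may converge to~$\Lambda$ very slowly~\cite{BS}. The next lemma only uses that their transverse measure decays, which happens at the rate~\eqref{decay_eq}. Put~$N_0=\lceil 2n\log_2(12/\eta)\rceil$, and let~$\mathcal{T}$ be the preimage of~$T_{-N_0\ell}$ in the universal cover. We define~$\kappa_j=+$ if some edge of~$\mathcal{T}$ crosses both the sides~$a$ and~$c$ of~$Q_j$, and~$\kappa_j=-$ otherwise.

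\begin{lem}
\label{sign_lemma}
If~$\varphi$ is pseudo-Anosov, then~$\Lambda\in C_\kappa$ for this sign vector~$\kappa$.
\end{lem}

\begin{proof}
By~\eqref{decay_eq}, the edges of~$\mathcal{T}$ have weight at most~$\delta=\eta/12$. Suppose that~$D_j>0$ for~$\Lambda$, and let~$B$ be the set of leaves that cross~$Q_j$ from~$a$ to~$c$. By Lemma~\ref{gap_lemma}, it has measure at least~$6\delta$. Choose a geodesic segment~$\omega$ in~$Q_j$ from~$b$ to~$d$. Every leaf of~$B$ crosses~$\omega$ once.

The leaves that meet a given triangle of~$\mathcal{T}$ have measure at most~$3\delta/2$. Hence, some edge~$\alpha$ of~$\mathcal{T}$ meets~$\omega$ in a point with leaves of~$B$ of measure at least~$2\delta$ on either side. Since~$\alpha$ has weight at most~$\delta$, it is disjoint from a leaf of~$B$ on either side. It thus lies between two leaves of~$B$, and each of its endpoints lies beyond~$a$ or beyond~$c$. They cannot both lie beyond the same side, because~$\alpha$ meets~$Q_j$. So~$\alpha$ crosses~$a$ and~$c$, and~$\kappa_j=+$.

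If~$D_j<0$, the same argument gives an edge of~$\mathcal{T}$ that crosses~$b$ and~$d$. Then no edge crosses~$a$ and~$c$, and~$\kappa_j=-$. If~$D_j=0$, either sign is correct.
\end{proof}

We use that rational linear programs can be solved in polynomial time~\cite{Sch}. The same is true for factoring integer polynomials~\cite{LLL}, for isolating their real roots, and for arithmetic, linear algebra and comparisons in a real number field whose generator is given by its minimal polynomial and an isolating interval.

\begin{prop}
\label{lamination_prop}
There is a polynomial time algorithm that takes a code of any mapping class~$\varphi$ and either reports failure, or returns a real algebraic number~$t>1$ and the normalised weights, in~$\mathbb{Q}(t)$, of a measured lamination that~$\varphi$ multiplies by~$t$. If~$\varphi$ is pseudo-Anosov, it does not fail.
\end{prop}

\begin{proof}
We first compute~$\kappa$. Record the position of~$T_{-N_0\ell}$ relative to~$T_j$ by listing their common edges and by counting, in every triangle of~$T_j$, the segments of each of six types: joining two given sides, or joining a given vertex to the opposite side. Along an edge, the segments are ordered by their type. The counts in two adjacent triangles thus determine the number of segments of each type in their union, and so the counts after the flip, by a bounded number of additions, subtractions and comparisons. In particular, they determine~$\kappa_j$. We start at~$j=-N_0\ell$ and perform~$(N_0+1)\ell$ flips. Each flip increases the total count by at most a constant factor, so all numbers have polynomially many digits.

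Next, let~$t>1$ be a real eigenvalue of~$A_\kappa$. Consider the linear program
$$\text{minimise }z\quad\text{subject to}\quad x\in C_\kappa,\quad \sum x_e=1,\quad |(A_\kappa x-tx)_e|\le z\ \text{ for all }e.$$
If it is feasible, the optimum is attained at a vertex, so it is zero or at least~$\eta$ by Cramer's rule and Lemma~\ref{determinant_lemma}. Replacing~$t$ with a rational number at distance less than~$\eta/4$ changes the optimum by less than~$\eta/4$. One rational linear program therefore decides whether~$X_{\kappa,t}$ is empty. In the same way, we decide for every inequality of~$C_\kappa$ whether it is an equality at some point of~$X_{\kappa,t}$.

If~$X_{\kappa,t}$ is a single point, this point is the unique solution of these equalities together with~$\sum x_e=1$ and~$A_\kappa x=tx$. We solve this system over~$\mathbb{Q}(t)$, and return the solution if it is unique and lies in~$C_\kappa$. If this happens for no~$t$, we report failure. By Lemma~\ref{sign_lemma}, we succeed whenever~$\varphi$ is pseudo-Anosov.
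\end{proof}

\section{Splitting down to a given weight}
\label{splitting_section}

In this section, all tracks carry a fixed measured lamination without closed leaves. For~$s>0$, a branch is \emph{$s$-heavy} if its weight is greater than~$s$, and an \emph{$s$-split} is a split of a large~$s$-heavy branch. A \emph{circle} in a track is an embedded closed train path. Once it is oriented, every other half-branch at one of its switches either \emph{enters} or \emph{leaves} it. The entering and the leaving half-branches have the same total weight, which we call the \emph{flux}. The flux is positive since there are no closed leaves.

The first lemma says that splitting can only be slow if it spirals around a circle. This phenomenon is familiar from the algorithms of Agol, Hass and Thurston~\cite{AHT} and of Erickson and Nayyeri~\cite{EN}.

\begin{lem}
\label{phase_lemma}
Let~$\tau$ be a track with at most~$m$ branches, all of weight at most~$2s$. Every sequence of~$s$-splits starting at~$\tau$ is finite. If, in all tracks of the sequence, every circle of~$s$-heavy branches has flux at least~$s/R$, then the sequence has length at most~$m^3(R+2)$.
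\end{lem}

\begin{proof}
We write heavy for~$s$-heavy. Call a split \emph{slow} if it is not central and the new branch is heavy. A slow split preserves the number of heavy branches, and every other~$s$-split lowers it. So at most~$m$ splits are not slow, and it remains to bound a run of consecutive slow splits.

At most one of the two small half-branches at a switch is heavy, and if one is, then so is the large one. The heavy branches therefore form disjoint embedded train paths, which are arcs or circles. We orient them, and call the remaining half-branches at their interior switches \emph{attachments}.

Consider a slow split, in the notation of Section~\ref{background}. The half-branches~$u_1$ and~$v_2$ have weight at least~$w(e')$, so they are heavy. The split replaces the heavy path~$u_1,e,v_2$ by~$u_1,e',v_2$. Its only effect is to exchange an entering attachment with the leaving attachment that directly follows it, and to lower the weight between them by the sum of their weights. In particular, the arcs, the circles and their attachments persist throughout the run.

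On an arc, each pair of attachments is exchanged at most once. Now consider a circle with~$p$ entering and~$q$ leaving attachments and flux~$\varepsilon$. Let~$E(u,v)$ be the number of times the entering attachment~$u$ has been exchanged with the leaving attachment~$v$. The attachments of either kind keep their cyclic order. Hence, changing one of the two arguments changes~$E$ by at most one, and all values of~$E$ lie between their minimum~$E_0$ and~$E_0+2$. The total weight of the circle has dropped by at least
$$E_0\sum_{u,v}\big(w(u)+w(v)\big)=E_0(p+q)\varepsilon.$$
Its~$p+q$ branches have weights in~$(s,2s]$ at all times, so~$E_0<s/\varepsilon$. Thus, the run contains at most~$pq(s/\varepsilon+2)$ splits on this circle, and is finite.

There are at most~$m$ attachments in total. Under the assumption on the flux, a run therefore has length at most~$m^2(R+2)/4$, and there are at most~$m+1$ runs.
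\end{proof}

\begin{lem}
\label{normal_lemma}
For every track~$\tau$ and every~$s>0$, all maximal sequences of~$s$-splits starting at~$\tau$ have the same finite length and end at the same track~$\tau[s]$. The weights of~$\tau[s]$ are at most~$s$.
\end{lem}

\begin{proof}
Applying Lemma~\ref{phase_lemma} with the thresholds~$2^ks,\dots,2s,s$, for large~$k$, we obtain one finite maximal sequence. It ends at a track with weights at most~$s$, since a branch of maximal weight is large. Two distinct large branches have no switch in common. So splitting one of them leaves the other large, with the same weight, and the two splits commute. The statement follows by induction on the length of the finite sequence.
\end{proof}

In particular, if we keep splitting a branch of maximal weight, we pass through~$\tau[s]$ for every~$s$. The next two lemmas are quantitative versions of the fact, used by Agol~\cite{Ag} and going back to Penner and Harer~\cite{PH}, that tracks for the same lamination have a common splitting.

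\begin{lem}
\label{shift_lemma}
If~$\tau$ and~$\tau'$ differ by a shift whose middle has weight greater than~$s$, then~$\tau[s]=\tau'[s]$.
\end{lem}

\begin{proof}
Let~$y_1,y_2,y_3$, of weights~$w_1,w_2,w_3$, merge into the half-branch~$f$, as~$(y_1y_2)y_3$ in~$\tau$ and as~$y_1(y_2y_3)$ in~$\tau'$. We use induction on the number of~$s$-splits from~$\tau$ to~$\tau[s]$. Since~$w(f)>s$, there is a large~$s$-heavy branch~$e$ in~$\tau$.

\emph{Case 1:~$e$ does not contain~$f$.}
Then~$e$ meets neither of the two switches of the shift, so it is also large in~$\tau'$. After splitting it in both tracks, they still differ by a shift with middle of weight~$w_2$, and we are done by induction.

\emph{Case 2:~$e$ contains~$f$.}
The other end of~$e$ is a third switch, at which~$e$ forks into~$z_1$, on the side of~$y_1$, and~$z_2$. Put~$u=w(z_1)$. By symmetry, it suffices to describe the following three situations. Every branch we split has weight at least~$w_2>s$, and each of the two tracks is split at least once.

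If~$u<w_1$, we split~$e$ in~$\tau'$. In~$\tau$, we split~$e$ and then the inner branch of the shift, which has become large. In both resulting tracks,~$y_1$ forks into~$z_1$ and a new branch, and this new branch merges with~$y_2$ and~$y_3$ into~$z_2$. The tracks differ by a shift with middle~$y_2$, and we are done by induction.

If~$u=w_1$, we perform the same splits, the last one in each track being central. In both tracks,~$y_1$ is now joined to~$z_1$, while~$y_2$ and~$y_3$ merge into~$z_2$. So the tracks are equal.

If~$w_1<u<w_1+w_2$, we split~$e$ and then the inner branch in both tracks. Now~$y_2$ forks into two branches, one merging with~$y_1$ into~$z_1$ and one merging with~$y_3$ into~$z_2$. Again the tracks are equal.
\end{proof}

\begin{lem}
\label{flip_lemma}
Let~$T'$ arise from~$T$ by flipping~$e$ to~$e'$. If~$s$ is smaller than every nonzero number among~$x_e$,~$x_{e'}$ and~$|D|/2$, then~$\tau_T[s]=\tau_{T'}[s]$.
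\end{lem}

\begin{proof}
The two tracks agree outside the quadrilateral. Inside it, the leaf segments form at most five parallel families: one for each corner, and one, of measure~$|D|/2$, that joins two opposite sides. Call a track \emph{separated} if, inside the quadrilateral, it has one branch for each nonempty family, and the branches that end at the same side merge into one.

If the branch of~$\tau_T$ across~$e$ forks in both triangles, then it is large, of weight~$x_e$, and splitting it gives a separated track. Otherwise,~$\tau_T$ is already separated. The same holds for~$\tau_{T'}$. Two separated tracks can only differ by the order of merging at a side where three families end. There are at most two such sides, and at each of them the middle family is the one of measure~$|D|/2$. We conclude with Lemmas~\ref{normal_lemma} and~\ref{shift_lemma}.
\end{proof}

We draw two consequences. Since any two triangulations~$T$ and~$T'$ are connected by flips,
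\begin{equation}
\label{germ_eq}
\tau_T[s]=\tau_{T'}[s]\quad\text{for all sufficiently small }s.
\end{equation}
Now let~$\varphi$ be pseudo-Anosov, and put~$\tau=\tau_{T_0}$. By Lemmas~\ref{gap_lemma} and~\ref{flip_lemma}, we have~$\tau[s]=\tau_{T_\ell}[s]$ for all~$s<\eta/2$. The track~$\varphi(\tau_{T_\ell})$ is the one associated with the triangulation~$T_0$ and the lamination~$\varphi(\Lambda)=\lambda\Lambda$, so it equals~$\lambda\tau$. Therefore,
\begin{equation}
\label{period_eq}
\varphi(\tau[s])=\lambda\cdot\tau[s/\lambda]\quad\text{for all }s<\eta/2.
\end{equation}

\section{Polynomial length of the splitting sequence}
\label{length_section}

It remains to bound the number of splits that lead to the periodic range~\eqref{period_eq}. We state this bound first, and deduce Theorem~\ref{conjugacy_thm} before proving it.

\begin{prop}
\label{length_prop}
Let~$\varphi$ be pseudo-Anosov with a code of size~$(n,\ell)$, and let~$0<s\le1$. Then~$\tau_{T_0}[s]$ is reached from~$\tau_{T_0}$ after at most~$216\,n^4\ell\,\big(\log_2(2/s)\big)^2$ splits.
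\end{prop}

\begin{proof}[Proof of Theorem~\ref{conjugacy_thm}]
Let~$\varphi$ and~$\psi$ be the given classes, on~$(S,P)$ and~$(S',P')$. The algorithm has three steps.
\begin{enumerate}
\item Apply Proposition~\ref{lamination_prop} to both codes. If it fails for one of them, or if the two factors differ, answer no. Otherwise, we have laminations~$\Lambda$ and~$\Lambda'$ with a common factor~$\lambda$. Let~$\tau$ and~$\tau'$ be their tracks for the initial triangulations. Let~$\eta$ be the smaller of the constants of the two codes, and choose a rational number~$s$ with~$\eta/(4\lambda)\le s<\eta/(2\lambda)$.
\item In each of~$\tau$ and~$\tau'$, keep splitting a branch of maximal weight until all weights are at most~$s$. If this takes longer than Proposition~\ref{length_prop} allows, or if some track does not fill, answer no. Put~$\sigma=\tau[s]$.
\item For every track~$\sigma'$ in the sequence starting at~$\tau'$, list the isotopy classes of orientation-preserving homeomorphisms~$h\colon(S,P)\to(S',P')$ such that~$h(\sigma)$ is a multiple of~$\sigma'$. If punctures are specified, keep only those~$h$ that match them. Answer yes exactly if some~$h$ satisfies~$h_*\varphi_*=\psi_*h_*$ on~$H_1(S\setminus P;\mathbb{Q})$.
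\end{enumerate}

\emph{Running time.}
Since~$\lambda\le3^\ell$, the number~$\log(1/s)$ is polynomially bounded, and so is the number of splits. Every new weight is the difference of two old ones, so all weights are elements of~$\mathbb{Q}(\lambda)$ of polynomial size. We store a track as a ribbon graph, together with the punctures in each complementary region. Whether it fills can be read off from its connectivity, its Euler characteristic and these punctures.

As~$\sigma$ and~$\sigma'$ fill, the classes~$h$ in step~(3) correspond to the isomorphisms of ribbon graphs that scale the weights by a constant and match the punctured regions. Such an isomorphism is determined by the image of one half-branch, so there are at most~$6n'$ candidates for each~$\sigma'$. Every split comes with a map that collapses the new track to the old one, and~$\tau$ collapses to the dual graph of~$T_0$. Composing these maps, we compute the surjection~$H_1(\sigma)\to H_1(S\setminus P)$, and similarly for~$\sigma'$. Linear algebra then gives the matrix of~$h_*$. The matrices of~$\varphi_*$ and~$\psi_*$ are computed flip by flip on the dual graphs. All of this takes polynomial time.

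\emph{Conjugate classes are accepted.}
Suppose~$\psi=h\varphi h^{-1}$. Then both classes are pseudo-Anosov with the same stretch factor, so we reach step~(3). We have~$h(\Lambda)=c\Lambda'$ for some~$c>0$. By~\eqref{germ_eq},
$$h(\tau[r])=c\cdot\tau'[r/c]$$
for all small~$r$. Take~$r=s\lambda^{-k}$ for large~$k$, and write~$r/c=t\lambda^{-k'}$ with~$s\le t<\lambda s$ and~$k'\ge0$. Both~$s$ and~$t$ are smaller than~$\eta/2$. By~\eqref{period_eq}, the track~$\tau[r]$ is a multiple of~$\varphi^k(\sigma)$, and~$\tau'[r/c]$ is a multiple of~$\psi^{k'}(\tau'[t])$. Hence,~$\psi^{-k'}h\varphi^k$ takes~$\sigma$ to a multiple of~$\tau'[t]$, which is one of the tracks~$\sigma'$. This map conjugates~$\varphi$ to~$\psi$, and matches the specified punctures if~$h$ does. So the answer is yes.

\emph{Accepted classes are conjugate.}
Suppose~$h$ passes the test in step~(3). Then~$h(\Lambda)$ is a multiple of~$\Lambda'$. We assume that~$\varphi$ is pseudo-Anosov; otherwise, we exchange the roles of the two classes in what follows. The class~$\theta=h^{-1}\psi^{-1}h\varphi$ fixes the measured lamination~$\Lambda$ and acts trivially on~$H_1(S\setminus P;\mathbb{Q})$. By~\eqref{germ_eq}, it preserves the filling track~$\tau[r]$ for small~$r$. It is therefore represented by a homeomorphism of finite order of the compact surface obtained by removing open discs around~$P$. If this homeomorphism were not the identity, all its fixed points would be isolated interior points of index one, and its Lefschetz number would be nonnegative. But this number equals~$\chi(S\setminus P)<0$. So~$\theta$ is trivial, that is,~$\psi=h\varphi h^{-1}$.
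\end{proof}

In view of Lemma~\ref{phase_lemma}, we have to show that heavy circles cannot have very small flux. The reason is that one flip changes the twisting around any given curve by a bounded amount, whatever the surface. This is the Lipschitz property of the annular projections of Masur and Minsky~\cite{MM}, of which we need a measured version.

\begin{lem}
\label{twist_lemma}
Suppose~$T_0$ is connected by~$J$ flips to a triangulation whose edges all have weight at most~$s/2$. Let~$\gamma$ be a circle of~$s$-heavy branches in a track obtained from~$\tau_{T_0}$ by splits. Then its flux~$\varepsilon$ satisfies~$s<2J\varepsilon$.
\end{lem}

\begin{proof}
The circle~$\gamma$ collapses to a closed train path of~$\tau_{T_0}$, so it is a normal curve for~$T_0$. It is not peripheral: as~$\Lambda$ has no peripheral part, some corner at each puncture has weight zero. Let~$\widetilde\gamma$ be a lift of~$\gamma$ to the universal cover, and let~$g$ be the corresponding hyperbolic deck transformation.

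Let~$\mathcal{L}$ be the~$g$-invariant set of lifted leaves whose train paths share a branch with~$\widetilde\gamma$. No leaf follows~$\widetilde\gamma$ forever, since~$\Lambda$ has no closed leaves. So every leaf of~$\mathcal{L}$ reaches~$\widetilde\gamma$ through an entering half-branch, and a fundamental domain~$\mathcal{L}_0$ for the action of~$g$ on~$\mathcal{L}$ has measure at most~$\varepsilon$. For a lifted edge~$\alpha$ that crosses the axis of~$g$, let~$I(\alpha)$ be the measure of the leaves of~$\mathcal{L}$ that cross~$\alpha$. This number is at most the weight of~$\alpha$, and
$$I(\alpha)=\int_{\mathcal{L}_0}\#\{k\in\mathbb{Z}: L\text{ crosses }g^k\alpha\}\,dL.$$
Suppose~$\alpha$ and~$\alpha'$ are two such edges that belong to the same lifted triangulation. Then their translates either coincide or alternate along the axis, and each translate separates the earlier ones from the later ones. A geodesic that crosses~$r$ translates of~$\alpha$ therefore crosses at least~$r-1$ translates of~$\alpha'$, and vice versa. It follows that~$|I(\alpha)-I(\alpha')|\le\varepsilon$.

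Choose a lifted edge~$\alpha_0$ of~$T_0$ that is crossed by~$\widetilde\gamma$. It crosses the axis, because~$\gamma$ is normal. As splitting only shrinks ties,~$\alpha_0$ contains a tie of a branch of~$\widetilde\gamma$. All leaves through this tie belong to~$\mathcal{L}$, so~$I(\alpha_0)>s$.

The common edges of two triangulations that differ by a flip have simply connected complementary regions, so one of them crosses the geodesic homotopic to~$\gamma$. For~$1\le i\le J$, let~$\alpha_i$ be a lift, crossing the axis, of such an edge for the~$i$th flip. Then~$\alpha_{i-1}$ and~$\alpha_i$ belong to the same lifted triangulation, and~$\alpha_J$ has weight at most~$s/2$. We obtain
$$s<I(\alpha_0)\le I(\alpha_J)+J\varepsilon\le s/2+J\varepsilon,$$
as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{length_prop}]
Put~$b=\log_2(2/s)\ge1$ and~$N=\lceil 2nb\rceil\le 3nb$. By~\eqref{decay_eq}, the edges of~$T_{-N\ell}$ have weight at most~$s/2$. Hence, Lemma~\ref{twist_lemma} applies with~$J=N\ell$ to every threshold greater than or equal to~$s$.

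The weights of~$\tau_{T_0}$ are at most one. We reach~$\tau_{T_0}[s]$ by splitting down to at most~$b$ successive thresholds~$\dots,4s,2s,s$. For each of them, Lemma~\ref{phase_lemma} applies with~$m=3n$ and~$R=2N\ell$. The total number of splits is at most
$$b\cdot 27n^3(2N\ell+2)\le 216\,n^4\ell b^2,$$
and by Lemma~\ref{normal_lemma} it does not depend on their order.
\end{proof}

\begin{remark}\emph{
Agol's veering triangulation of the fully punctured mapping torus of~$\varphi$ has one tetrahedron for each split in a period of the splitting sequence~\cite{Ag}. By~\eqref{period_eq} and Proposition~\ref{length_prop}, it has~$O\big(n^8\ell(\ell+\log n)^2\big)$ tetrahedra, with an absolute implied constant.
}\end{remark}

\section{Codes for braids and their closures}
\label{braid_section}

To deduce Theorem~\ref{braid_thm}, we only have to produce codes of polynomial size. We work with the trivalent ribbon graphs dual to ideal triangulations. A flip then becomes a Whitehead move, which contracts an edge and expands the resulting vertex in the other way.

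\begin{lem}
\label{dehn_lemma}
Let~$\gamma$ be an embedded cycle of length~$k$ in the graph dual to~$T$. The Dehn twist about~$\gamma$ and its inverse have codes that start at~$T$, use at most~$k^2$ flips, and can be computed in polynomial time.
\end{lem}

\begin{proof}
At each vertex of~$\gamma$, one further half-edge is attached, on the left or on the right. If they are all on the same side, then~$\gamma$ is peripheral and the twist is trivial. Otherwise, a Whitehead move on an edge of~$\gamma$ between a left and a right attachment exchanges their order. Slide the left attachments once around~$\gamma$, keeping the right ones fixed. Every left attachment passes every right one once, so this takes at most~$k^2$ moves. The result is the image of the graph under the Dehn twist or its inverse, according to the direction of the slide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{braid_thm}]
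(i) Let~$K$ be a knot that is the closure of a homogeneous word of length~$c$. The canonical Seifert surface~$\Sigma$ is a ribbon graph with one vertex for each strand and one edge for each letter. Any two consecutive occurrences of the same generator give an embedded cycle. The surface~$\Sigma$ is an iterated Murasugi sum of Hopf bands along these cycles. It is therefore a fibre surface, and its monodromy is the product of the corresponding Dehn twists, with order and signs determined by the word~\cite{St,Ga}.

If~$\Sigma$ is a disc for one of the two words, then one knot is trivial and the other is hyperbolic, and we answer no. Otherwise, we make the graph trivalent by removing leaves, erasing bivalent vertices and expanding the other vertices into trees. The cycles remain embedded. By Lemma~\ref{dehn_lemma}, we obtain a code of size~$(O(c),O(c^3))$ for the monodromy, considered as a mapping class of the once-punctured surface~$\mathrm{int}\,\Sigma$. The monodromy of a hyperbolic fibred knot is pseudo-Anosov~\cite{Th}, so Theorem~\ref{conjugacy_thm} decides whether the two monodromies are conjugate.

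Isotopic oriented knots have conjugate monodromies, since the fibration is unique. Conversely, a conjugacy yields an orientation-preserving homeomorphism of the knot exteriors that takes an oriented fibre to an oriented fibre. No nontrivial surgery on a nontrivial knot gives the~$3$-sphere~\cite{GL}, so this homeomorphism preserves meridians and extends to the~$3$-sphere. Hence, the oriented knots are isotopic.

(ii) Let~$k\ge3$ be the number of strands. The quotient of the braid group by its centre is the group of mapping classes of a sphere with~$k+1$ punctures that fix one puncture~$\infty$. The centre is generated by the full twist, whose exponent sum is nonzero. Thus, two braids are conjugate if and only if they have the same exponent sum and their images are conjugate by a class that fixes~$\infty$.

Take the trivalent graph that consists of a small loop around each of the~$k$ finite punctures, joined by stalks to a horizontal path, with the two bivalent vertices erased. After at most one Whitehead move, the~$i$th and the~$(i+1)$st stalk meet at a vertex. The generator~$\sigma_i$ is then supported in a twice-punctured disc, which the graph meets in a way that depends neither on~$i$ nor on~$k$. So~$\sigma_i^{\pm1}$ has a code with a bounded number of flips, and a word of length~$c$ has a code of size~$(3k-3,O(c))$. We conclude by Theorem~\ref{conjugacy_thm}, with~$\infty$ as the specified puncture.
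\end{proof}

\end{document}
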